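\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\J}{\mathscr{J}}
\newcommand{\V}{\mathscr{V}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Aut}{\operatorname{Aut}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Free transport for Kleinian and one-relator groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct free transport along $\ell^2$-cocycles of free groups by inverting a Fox Jacobian. As an application, every non-elementary convex cocompact Kleinian group of infinite covolume, and a generic one-relator group on at least three generators, has a finite index subgroup whose von Neumann algebra is a free group factor.
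\end{abstract}

\maketitle

\section{Introduction}

In free probability, a transport map realizes a prescribed non-commutative law inside a given von Neumann algebra. It always gives an embedding, and it gives an isomorphism when it can be inverted. Guionnet and Shlyakhtenko \cite{GS} constructed invertible transport for small perturbations of the semicircular law, and Nelson \cite{N} did so for free quasi-free states. In Nelson's application to $q$-deformed Araki-Woods algebras, the natural derivations differ from the required ones by an element $\Xi_q$ of a tensor algebra. Inverting this element produces a Schwinger-Dyson equation, and transport then identifies the algebra.

We consider the question of which groups $\Gamma$ have $L(\Gamma)$ isomorphic to a free group factor. Dykema \cite{Dyk} treated free products of amenable groups. The case of Fuchsian groups was asked by de la Harpe and Voiculescu (\emph{cf.} \cite{dlH2}) and was recently settled by Shlyakhtenko \cite{S1}, who showed that a commutator generates a freely complemented subalgebra of $L(\F_2)$. It is also now known that the free group factors are all isomorphic \cite{OAI}; see \cite{S2} for $C^*$-algebraic versions. The examples known to us are, up to finite index, assembled from amenable groups along amenable subgroups. This leaves out the two classical generalizations of surface groups, namely Kleinian groups and one-relator groups. As far as we know, it was open whether the factor of a generic one-relator group, or of a hyperbolic $3$-manifold with totally geodesic boundary, even embeds in a free group factor.

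We answer the question for these groups up to finite index. Let $\Gamma=N\rtimes\langle t\rangle$ be finitely generated, where $N$ is a non-trivial free group and $t$ has infinite order. Assume that no non-trivial finitely generated subgroup of $N$ is normalized by an element outside $N$. We prove in Theorem \ref{main} that
	\[
		L\big(N\rtimes\langle t^R\rangle\big)\cong L(\F_\infty)\qquad\text{for all sufficiently large }R.
	\]
Known results in group theory then show that each of the following groups, if it is not virtually cyclic, has a finite index subgroup $\Gamma_0$ with $L(\Gamma_0)\cong L(\F_2)$ (Corollary \ref{examples}):
\begin{itemize}
\item a convex cocompact Kleinian group of infinite covolume;
\item a one-relator group whose relator has primitivity rank different from $2$.
\end{itemize}
The second class contains the one-relator groups with torsion and the generic one-relator groups on at least three generators. The factors of all these groups therefore embed in $L(\F_2)$. The first class contains the groups of compact hyperbolic $3$-manifolds with non-empty totally geodesic boundary, which do not virtually split over any amenable subgroup. We do not know whether the passage to a finite index subgroup can be avoided.

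A role loosely analogous to that of $\Xi_q$ is played here by the Jacobian $\J$ of a tuple of words in a free group. Inverting $\J\J^*$ gives derivations that move one word and fix the others. An identity of Schwinger-Dyson type shows that the associated flows preserve the law, and the inverse transport is obtained by running them backwards. There are two differences from \cite{N}. Our transport is not monotone. Also, $\J\J^*$ is not close to the identity, and its invertibility comes from the geometry of a large cyclic cover.

Several ingredients come from elsewhere. The flow in Lemma \ref{flow}, the use of long words in Lemma \ref{small}, and the iteration in Proposition \ref{absorb} are ideas of \cite{OAI}, which we need relative to a subgroup. Deformations of group factors driven by a cocycle and a free Brownian motion appear in \cite{Dab}. Free complementation of the edge group is the strategy of \cite{S1}. Our condition on $\J$ is a spectral gap version of the $L^2$-independence of \cite{AJ}. The main new steps are the exact transport of Proposition \ref{exact}, which applies to subgroups of any finite rank, and the gap in Proposition \ref{gap}.

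Section \ref{prelim} fixes notation. In Section \ref{construction} we construct the transport and deduce a free complementation theorem. In Section \ref{application} we verify its hypothesis for free-by-cyclic groups and draw the consequences.

\section{Preliminaries}\label{prelim}

\subsection{Group factors and free products.}

We identify group elements with their unitaries in the left regular representation $\lambda$, and write $\tau$ for the trace. All homomorphisms of von Neumann algebras preserve the trace. Their pointwise convergence in $\|\cdot\|_2$ can therefore be tested on generators. For the basic facts of free probability we refer to \cite{VDN}.

In this section and the next, $F$ is a free group with basis $a_1,\ldots,a_n$ and word length $|\cdot|$. Let $K$ be the von Neumann algebra of a free Brownian motion $(S_t)_{0\leq t\leq1}$. Then $K\cong L(\F_\infty)$, and we fix free Haar unitary generators $C_1,C_2,\ldots$ of $K$. Put
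	\[
		M=L(F)*K=L(F*\F_\infty).
	\]
For $\gamma\in F$, let $M_\gamma$ be the weakly closed span of the elements of $F*\F_\infty$ that map to $\gamma$ when the $C_l$ are sent to $e$. These spaces are mutually orthogonal, $M_\gamma M_{\gamma'}\subset M_{\gamma\gamma'}$, and $K\subset M_e$.

\begin{lem}\label{freenorm}
Suppose two subgroups $A,B$ of a group generate their free product. If $x\in L(A)$ and $y\in L(B)$ are contractions, then $\|xy\|\leq\|x\|_2+\|y\|_2$.
\end{lem}
\begin{proof}
We may work in $\ell^2(A*B)$. Let $P$ be the projection onto the reduced words that begin with a non-trivial element of $A$. Then $\|x(1-P)\|=\|x\|_2$ and $\|y^*P\|\leq\|y\|_2$.
\end{proof}

\subsection{Cocycles and the Jacobian.}

A \emph{cocycle} is a map $D\colon F\to\ell^2(F)$ with $D(gh)=D(g)+\lambda(g)D(h)$. Its values on the basis can be chosen freely, and
	\[
		D(g)=\sum_j\lambda\Big(\frac{\partial g}{\partial a_j}\Big)D(a_j),
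	\]
where $\partial g/\partial a_j\in\Z F$ is the Fox derivative. We call $D$ \emph{tempered} if its values are real functions and
	\[
		\sum_{j,\gamma}(1+|\gamma|)^2D(a_j)(\gamma)^2<\infty .
	\]

\begin{defi}
The \emph{Jacobian} of $(h_1,\ldots,h_r)\in F^r$ is $\J=(\partial h_i/\partial a_j)_{ij}$, viewed as an operator $\ell^2(F)^n\to\ell^2(F)^r$. The tuple is \emph{regular} if $\J\J^*$ is invertible. Equivalently, the values $D(h_1),\ldots,D(h_r)$ of a cocycle can be prescribed arbitrarily.
\end{defi}

\begin{lem}\label{cocycles}
Let $(h_1,\ldots,h_r)$ be regular. There is a constant $c$ with the following property. For every $i$ and every finitely supported real $\xi\in\ell^2(F)$, there is a tempered cocycle with $D(h_i)=\xi$, $D(h_l)=0$ for $l\neq i$, and $\max_j\|D(a_j)\|\leq c\|\xi\|$.
\end{lem}
\begin{proof}
Set $(D(a_j))_j=\J^*(\J\J^*)^{-1}(0,\ldots,\xi,\ldots,0)$. Only temperedness needs proof. With $b=\|\J\|^2$ we have $(\J\J^*)^{-1}=b^{-1}\sum_{k\geq0}(1-b^{-1}\J\J^*)^k$. The $k$th term has real coefficients, is supported in a ball of radius $O(k)$, and has exponentially small norm.
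\end{proof}

\section{Construction of the transport map}\label{construction}

\subsection{Finitely supported cocycles.}

Let $S\in K$ be the increment of the Brownian motion over an interval of length $\Delta\leq1$. The elements $S^\gamma=\gamma S\gamma^{-1}$, $\gamma\in F$, are free semicirculars of variance $\Delta$. For finitely supported real $\xi$, write $s(\xi)=\sum_\gamma\xi(\gamma)S^\gamma$.

\begin{lem}\label{flow}
Let $D$ be a real cocycle with finitely supported values. There is $\alpha_D\in\Aut(M)$ that fixes $K$ pointwise, preserves $W^*(F,S)$ and each $M_\gamma$, and satisfies $\alpha_D^{-1}=\alpha_{-D}$. Moreover, for $g\in F$,
	\begin{equation}\label{taylor}
		\alpha_D(g)=g+is(D(g))g-\tfrac12\Delta\|D(g)\|^2g+R_g+R_g',
	\end{equation}
where $R_g\in W^*(F,S)\ominus L(F)$, $\|R_g\|=O(\Delta)$ and $\|R_g'\|=O(\Delta^{3/2})$. The constants depend only on $D$ and $g$.
\end{lem}
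\begin{proof}
By the cocycle identity, the formulas $\V(g)=is(D(g))g$ and $\V(S)=0$ define a $*$-derivation of the algebraic free product $\mathscr{P}=\C F*\C[S]$. We first check the integration by parts identity
	\begin{equation}\label{SD}
		\tau(\V p)=0,\qquad p\in\mathscr{P}.
	\end{equation}
The algebra $\mathscr{P}$ is spanned by the products $pg$ with $p$ a polynomial in the $S^\gamma$ and $g\in F$. Since $\V(pg)\in M_g$, only $g=e$ matters. We have
	\[
		\V(S^\gamma)=i\sum_{\gamma'}D(\gamma)(\gamma')\,[S^{\gamma'},S^\gamma].
	\]
So on a given polynomial, $\V$ is a finite linear combination of derivations that send one generator $S^\gamma$ to $i[S^{\gamma'},S^\gamma]$ and annihilate the others. Such a derivation generates the automorphisms that conjugate $S^\gamma$ by $\exp(itS^{\gamma'})$ and fix the other generators. These preserve the trace, by freeness. This proves (\ref{SD}).

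Now solve in $C^*(F,S)^n$ the polynomial differential equation
	\[
		\dot A_j=i\sum_\gamma D(a_j)(\gamma)A_\gamma SA_\gamma^*\,A_j,\qquad A_j(0)=a_j,
	\]
where $A_\gamma$ is the word $\gamma$ in the $A_j$ and $A_j^*$. The factor in front of $A_j$ is skew-adjoint, so the solution is unitary and exists for all time. It is real analytic in $t$, and Picard iteration shows $A_j(t)\in M_{a_j}$. For $p\in\mathscr{P}$, the $k$th derivative of $\tau(p(A(t),S))$ at $0$ is $\tau(\V^kp)$, which vanishes for $k\geq1$. Hence $(A(t),S)$ has the same law as $(a,S)$.

We obtain endomorphisms $\alpha^t$ of $W^*(F,S)$, and uniqueness of solutions gives $\alpha^t\alpha^u=\alpha^{t+u}$. Since $W^*(S)$ is a free factor of $K$, we can extend $\alpha_D=\alpha^1$ by the identity on $K$. Reversing time gives $\alpha_D^{-1}=\alpha_{-D}$.

Finally, $\V^k(g)$ is homogeneous of degree $k$ in $S$, so Taylor's formula gives $\alpha_D(g)=g+\V g+\frac12\V^2g+O(\Delta^{3/2})$. Here
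	\[
		\V^2g=\big(i\V(s(D(g)))-s(D(g))^2\big)g .
	\]
The bracket lies in $M_e$ and has trace $-\Delta\|D(g)\|^2$. So the conditional expectation of $\V^2g$ onto $L(F)$ is $-\Delta\|D(g)\|^2g$, and (\ref{taylor}) follows.
\end{proof}

\subsection{Tempered cocycles.}

The cocycles of Lemma \ref{cocycles} usually have infinite support. To handle them we compose many flows of short duration, each with a new increment. This gives estimates that depend only on a weighted $\ell^2$-norm.

\begin{prop}\label{brownian}
There are a non-scalar unitary $U\in K$ and a constant $c$ with the following property. For every tempered cocycle $D$ there is $\theta\in\Aut(M)$, fixing $K$ pointwise, such that for all $g\in F$:
\begin{enumerate}
\item[(i)] $\|\theta(g)-g\|_2\leq\|D(g)\|+\frac12\|D(g)\|^2$;
\item[(ii)] $\|\theta(g)-Ug\|_2\leq c\|D(g)-\delta_e\|$ whenever $\|D(g)-\delta_e\|\leq1$.
\end{enumerate}
\end{prop}
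\begin{proof}
Call a process $x(t)$ \emph{adapted} if $x(t)\in W^*(F,S_u:u\leq t)$. For adapted step processes, $\int x\,dS\,y$ is a finite sum. If $x_\gamma(t)\in M_\gamma$, then freeness of the increments and orthogonality of the $M_\gamma$ give
	\begin{equation}\label{isometry}
		\Big\|\sum_\gamma\int_0^tx_\gamma\,dS\,y_\gamma\Big\|_2^2=\sum_\gamma\int_0^t\|x_\gamma(u)\|_2^2\,\|y_\gamma(u)\|_2^2\,du .
	\end{equation}

Suppose first that $D$ has finitely supported values. Divide $[0,1]$ into $m$ intervals of length $\Delta$. Let $\alpha_k$ be the automorphism of Lemma \ref{flow} for the $k$th increment, and put
	\[
		A_g(t)=\alpha_1\alpha_2\cdots\alpha_{\lfloor t/\Delta\rfloor}(g).
	\]
This is an adapted unitary step process in $M_g$, and it is multiplicative in $g$. Apply $\alpha_1\cdots\alpha_{k-1}$ to (\ref{taylor}) for $\alpha_k$ and sum over $k$. The terms coming from $R_g$ are martingale differences, so they are mutually orthogonal. We obtain
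	\begin{equation}\label{sde}
		A_g(t)=g+i\sum_\gamma D(g)(\gamma)\int_0^tA_\gamma\,dS\,A_\gamma^*A_g-\tfrac12\|D(g)\|^2\int_0^tA_g\,du+\mathcal{E}_g(t),
	\end{equation}
with $\sup_t\|\mathcal{E}_g(t)\|_2=O(\Delta^{1/2})$. Note that $(\alpha_1\cdots\alpha_m)^{-1}$ is given by the same construction, applied to $-D$ and the reversed Brownian motion $S_1-S_{1-t}$.

Now let $D$ be tempered. Define $D_L$ by restricting each $D(a_j)$ to the ball of radius $L$. Choose $\Delta_L\to0$ so small that the errors in (\ref{sde}), for $\pm D_L$ and $|g|\leq L$, are at most $1/L$. Let $\theta_L$ be the resulting product $\alpha_1\cdots\alpha_m$.

Let $A$ and $A'$ be the processes for $L$ and $L'$, and put $d(t)=\max_j\|A_{a_j}(t)-A'_{a_j}(t)\|_2$. By unitarity, $\|A_\gamma(t)-A'_\gamma(t)\|_2\leq|\gamma|\,d(t)$. Subtract the two equations (\ref{sde}) for $g=a_j$. Changing $D_L$ to $D_{L'}$ costs $o(1)$ as $L,L'\to\infty$. The remaining difference of the stochastic terms is
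	\[
		i\sum_\gamma D_L(a_j)(\gamma)\int_0^t\Big[(A_\gamma-A_\gamma')\,dS\,A_\gamma^*A_{a_j}+A_\gamma'\,dS\,\big(A_\gamma^*A_{a_j}-A_\gamma'^*A'_{a_j}\big)\Big].
	\]
By (\ref{isometry}) and temperedness,
	\[
		d(t)^2\leq c_D\int_0^td(u)^2\,du+o(1),
	\]
where $c_D$ does not depend on $L$ or $L'$. Gronwall's inequality shows that $\theta_L(a_j)$ is Cauchy. Hence $\theta_L$ converges pointwise to an endomorphism $\theta$ that fixes $K$. The same argument applies to $\theta_L^{-1}$, so $\theta$ is an automorphism. Estimate (i) follows from (\ref{sde}) and (\ref{isometry}), because $D_L(g)\to D(g)$.

For the group $\Z=\langle a\rangle$ and the cocycle $a\mapsto\delta_e$, the construction gives $A_a(t)=U(t)a$, where $U(t)\in K$ is a product of exponentials of increments. It satisfies
	\[
		U(t)=1+i\int_0^tdS\,U-\tfrac12\int_0^tU\,du+O(\Delta^{1/2}).
	\]
As above, $U(1)$ converges when $\Delta\to0$ to a unitary $U\in K$. Taking traces gives $\tau(U)=e^{-1/2}$, so $U$ is not a scalar.

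For (ii), put $\epsilon=\|D(g)-\delta_e\|\leq1$ and subtract the equation for $U(t)g$ from (\ref{sde}). The stochastic term of the difference is
	\[
		i\sum_\gamma(D_L(g)-\delta_e)(\gamma)\int_0^tA_\gamma\,dS\,A_\gamma^*A_g+i\int_0^tdS\,\big(A_g-U(\cdot)g\big).
	\]
Also $|\,\|D(g)\|^2-1|\leq3\epsilon$. Thus $f(t)=\|A_g(t)-U(t)g\|_2^2$ satisfies $f(t)\leq c'\big(\epsilon^2+\int_0^tf\big)+o(1)$ with an absolute constant $c'$. Gronwall's inequality gives (ii).
\end{proof}

\subsection{Transport to free generators.}

We next replace $U$ by an arbitrary unitary of $K$. By a theorem of de la Harpe \cite{dlH1}, the projective unitary group of a $\mathrm{II}_1$ factor is simple as an abstract group. Hence a normal subgroup of $\mathcal{U}(K)$ that contains $U$ contains a scalar multiple of every unitary.

\begin{prop}\label{exact}
If $(h_1,\ldots,h_r)$ is regular, then some automorphism of $M$ sends $h_i$ to $C_i$ for every $i\leq r$. In particular, the $h_i$ freely generate a subgroup of $F$.
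\end{prop}
\begin{proof}
Let $\mathcal{G}_i$ be the set of $W\in\mathcal{U}(K)$ for which there is $\theta\in\Aut(M)$ that fixes $K$ pointwise, fixes $h_l$ for $l\neq i$, and sends $h_i$ to $Wh_i$. Composition and inversion show that $\mathcal{G}_i$ is a subgroup. It is normal: conjugating $\theta$ by $\mathrm{id}_{L(F)}*\operatorname{Ad}v$, for $v\in\mathcal{U}(K)$, replaces $W$ by $vWv^*$. It contains $U$, by Lemma \ref{cocycles} with $\xi=\delta_e$ and Proposition \ref{brownian}.

So $z_iC_i\in\mathcal{G}_i$ for some scalar $z_i$. Composing over $i$ gives $\theta$ with $\theta(h_i)=z_iC_ih_i$ for all $i$. There is also $\psi\in\Aut(M)$ that sends $C_i$ to $z_iC_ih_i$ for $i\leq r$ and fixes the other free generators of $F*\F_\infty$. Take $\psi^{-1}\theta$.
\end{proof}

\subsection{Removing the auxiliary variables.}

In this subsection we assume that $(h_1,\ldots,h_r,b_1,b_2,b_3)$ is regular. We show that $L(F)$ absorbs $K$ while the $h_i$ stay fixed.

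\begin{lem}\label{small}
There are $g_k\in F$ and tempered cocycles $D_k$, vanishing on $h_1,\ldots,h_r$, such that $D_k(a_j)\to0$ for all $j$ and $D_k(g_k)\to\delta_e$.
\end{lem}
\begin{proof}
Put $p_0=e$ and $p_l=p_{l-1}\,b_1\,b_2^lb_3b_2^{-l}$. Since $b_1,b_2,b_3$ are free, so are $p_1,p_2,\ldots$. Let $T=p_0+\cdots+p_{L-1}$. If $D(b_2)=D(b_3)=0$, then $D(p_L)=TD(b_1)$.

By the free central limit theorem, $L^{-1/2}T$ converges in $*$-moments to a circular element $x$. The law of $xx^*$ has no atom at $0$. So for $\epsilon>0$ there is a real polynomial $f$ with $\|xx^*f(xx^*)-1\|_2<\epsilon$. The real, finitely supported vector
	\[
		\xi=L^{-1}T^*f(L^{-1}TT^*)\delta_e
	\]
has norm $O(L^{-1/2})$, and $\|T\xi-\delta_e\|<\epsilon$ for large $L$. Apply Lemma \ref{cocycles} with $D(b_1)=\xi$, and take $g=p_L$.
\end{proof}

\begin{lem}\label{capture}
Let $y\in M$ and $\epsilon>0$. There are $x\in\C F$ and $\theta\in\Aut(M)$, fixing every $h_i$, with $\|\theta(x)-y\|_2<\epsilon$ and $\|\theta(a_j)-a_j\|_2<\epsilon$ for all $j$.
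\end{lem}
\begin{proof}
Let $\mathcal{G}$ be the set of $W\in\mathcal{U}(K)$ for which there are $\theta_k\in\Aut(M)$, fixing $K$ pointwise and fixing the $h_i$, such that
	\[
		\|\theta_k(a_j)-a_j\|_2\to0\ \text{ for all }j,\qquad\|\theta_k(g_k)-Wg_k\|_2\to0 .
	\]
Automorphisms are isometric, so $\mathcal{G}$ is a normal subgroup as in the proof of Proposition \ref{exact}. It contains $U$, by Lemma \ref{small} and Proposition \ref{brownian}. So for each $l$ it contains some multiple $z_lC_l$.

Take $\theta_k$ for this element. Conjugate it by the automorphism that sends $C_l$ to $C_lg_k^{-1}$ and fixes the other free generators. For large $k$ we obtain an automorphism $\theta^{(l)}$ and an element $g^{(l)}=g_k$ with the following properties. The automorphism fixes the $h_i$ and all $C_{l'}$ with $l'\neq l$. It is as close to the identity on the $a_j$ as we wish. Finally, $\theta^{(l)}(g^{(l)})$ is as close to $z_lC_l$ as we wish.

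Approximate $y$ by a $*$-polynomial in $a_1,\ldots,a_n,C_1,\ldots,C_p$. Choose $\theta^{(1)},\ldots,\theta^{(p)}$ in turn, each one nearly fixing the $a_j$ and the previously chosen $g^{(l)}$. Then $\theta=\theta^{(1)}\cdots\theta^{(p)}$ nearly fixes the $a_j$, and $\theta(g^{(l)})$ is close to $z_lC_l$ for all $l\leq p$. To obtain $x$, substitute $\bar z_lg^{(l)}$ for $C_l$ in the polynomial.
\end{proof}

\begin{prop}\label{absorb}
There is an isomorphism $L(F)\to M$ that fixes $h_1,\ldots,h_r$.
\end{prop}
\begin{proof}
Let $(y_k)$ be a sequence in $M$ all of whose tails are $\|\cdot\|_2$-dense, and put $\Theta_0=\mathrm{id}$. Apply Lemma \ref{capture} to $\Theta_{k-1}^{-1}(y_k)$, obtaining $\theta_k$ and $x_k\in\C F$, and put $\Theta_k=\Theta_{k-1}\theta_k$. We can arrange that $\|\Theta_k(x_k)-y_k\|_2<2^{-k}$, and that $\theta_k$ moves each of $a_1,\ldots,a_n,x_1,\ldots,x_{k-1}$ by less than $2^{-k}$.

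Then $\Theta_k$ converges on $L(F)$ to an embedding $\iota$ that fixes the $h_i$, and $\|\iota(x_k)-y_k\|_2\leq2^{1-k}$. The range of $\iota$ is a dense von Neumann subalgebra, so it is $M$.
\end{proof}

\subsection{Summary of results.}

Propositions \ref{exact} and \ref{absorb} together give the following.

\begin{thm}\label{complement}
Let $F$ be a finitely generated free group and let $(h_1,\ldots,h_r,b_1,b_2,b_3)$ be a regular tuple in $F$. Then $h_1,\ldots,h_r$ freely generate a subgroup $\Lambda$, and there is an isomorphism
	\[
		L(F)\cong L(\Lambda*\F_\infty)
	\]
that is the identity on $L(\Lambda)$.
\end{thm}

The case $r=0$, $F=\F_3$ recovers the isomorphism $L(\F_3)\cong L(\F_\infty)$ of \cite{OAI}.

\section{Application to free-by-cyclic groups}\label{application}

Let $\Gamma=N\rtimes\langle t\rangle$ be finitely generated, with $N$ a non-trivial free group and $t$ of infinite order. Write $\phi$ for conjugation by $t$. We assume:
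	\begin{equation}\label{hyp}
		\text{no non-trivial finitely generated subgroup of $N$ is normalized by an element of $\Gamma\setminus N$.}
	\end{equation}
Some such hypothesis is needed, as the example $\F_2\times\Z$ shows.

\subsection{A splitting of $\Gamma$.}

We use repeatedly the consequence of Kurosh's theorem that a free factor meets any subgroup in a free factor of that subgroup. The next lemma refines a theorem of Feighn and Handel; compare \cite{CW}.

\begin{lem}\label{splitting}
There are finitely generated subgroups $H\subset G$ of $N$, with $\phi(H)\subset G$, such that $H$ is a non-trivial free factor of $N$ and $\Gamma$ is the HNN extension of $G$ over $\phi|_H$ with stable letter $t$.
\end{lem}
\begin{proof}
By \cite[Theorem 1.2]{FH}, $\Gamma$ is the HNN extension, with stable letter $t$, of a finitely generated subgroup $A*B=\langle A,\phi(A)\rangle$ of $N$ over $\phi|_A$. Write $A_i=\phi^i(A)$ and $B_i=\phi^i(B)$. By the normal form theorem, $N$ is the increasing union of the groups
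	\[
		N_k=E_k*B_0*B_1*\cdots,\qquad E_k=A_{-k}*B_{-k}*\cdots*B_{-1}\supset A .
	\]
Let $H$ be the smallest free factor of $N$ containing $A$. It is finitely generated. In any subgroup of $N$ that contains $H$, it is still the smallest free factor containing $A$. The same holds for $\phi(H)$ and $\phi(A)$.

Choose $k$ with $H,\phi(H)\subset N_k$. Then $H$ is a free factor of $E_k$. So $G=H*B_0$ is a free factor of $N_k$ containing $\phi(A)$, and therefore $\phi(H)\subset G$. The HNN extension of $G$ over $\phi|_H$ maps onto $\Gamma$. The kernel of its homomorphism to $\Z$ is an increasing union of conjugates of $H*B_0*B_1*\cdots$. This group embeds in $N_k$, so the map onto $\Gamma$ is injective.
\end{proof}

Put $H_i=\phi^i(H)$ and $G_i=\phi^i(G)$. For $i<j$, let $G_{i,j}=G_{j,i}$ be the finitely generated free group generated by $G_i,\ldots,G_{j-1}$. It contains each of $H_i,\ldots,H_j$ as a free factor, and
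	\begin{equation}\label{amalgam}
		G_{i,l}=G_{i,j}*_{H_j}G_{j,l},\qquad i<j<l.
	\end{equation}
The group $N\rtimes\langle t^R\rangle$ is the HNN extension of $G_{0,R}$ over $\phi^R\colon H_0\to H_R$.

\begin{lem}\label{pingpong}
There is $k_0$ such that, if $k\geq1$ and $R\geq2k+2k_0$, then $G_{R-k,R}$ and $gG_{0,k}g^{-1}$ generate their free product for every $g\in N$.
\end{lem}
\begin{proof}
Let $\mathcal{F}_m$ be the set of $N$-conjugacy classes of non-trivial intersections $\bigcap_{i=0}^mg_iH_ig_i^{-1}$ with $g_i\in N$. By Kurosh's theorem this is a free factor system: it has representatives $Y_1,\ldots,Y_p$ such that $Y_1*\cdots*Y_p$ is a free factor of $H$. The integer $\sum_l(2\operatorname{rank}Y_l-1)$ strictly decreases under a proper refinement of free factor systems.

The system $\mathcal{F}_{m+1}$ refines both $\mathcal{F}_m$ and $\phi(\mathcal{F}_m)$. Hence $\mathcal{F}_{m+1}=\mathcal{F}_m=\phi(\mathcal{F}_m)$ for some $m$. A power of $\phi$ then fixes each class in $\mathcal{F}_m$, so $\mathcal{F}_m$ is empty by (\ref{hyp}). Put $k_0=m+1$.

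The Bass-Serre tree has vertices $gG_i$ and edges $gH_i$, with $g\in N$. We call $i$ their height. The free factor $H_i$ is malnormal in $N$, so a non-trivial element of $N$ fixes at most one edge of each height. A path that it fixes is therefore monotone in height, and has fewer than $k_0$ edges.

The two subgroups in the statement preserve subtrees with vertex heights in $[R-k,R-1]$ and in $[0,k-1]$. The bridge $I$ between these subtrees has more than $2k_0$ edges. A non-trivial element of either subgroup takes $I$ to a segment that overlaps $I$ in fewer than $k_0$ edges, all at the corresponding end. So in the chain of translates of $I$ along an alternating word, each translate keeps an edge after cancellation. Such a word is therefore non-trivial.
\end{proof}

\subsection{Invertibility of the Jacobian.}

In this subsection cocycles take values in $\ell^2(N)$. Fix a basis of $H$, of size $q$, and use its translates as bases of the $H_i$. A cocycle on $H_i$ is then an element of $\ell^2(N)^q$. The cocycles on $G_{i,j}$ likewise form a Hilbert space, whose norm depends on the choice of basis only up to equivalence.

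By (\ref{amalgam}), cocycles on $G_{i,j}$ and $G_{j,l}$ that agree on $H_j$ can be glued. Since $H_j$ is a free factor of both groups, every cocycle on one of them extends to $G_{i,l}$.

For $i\neq j$, extend the basis of $H_j$ to a basis of $G_{i,j}$. Let $D'$ denote the values of a cocycle $D$ on the new basis elements. Then
	\[
		D|_{H_i}=X_{ij}\,D|_{H_j}+Y_{ij}D'
	\]
for matrices $X_{ij},Y_{ij}$ over $\Z G_{i,j}$, acting through $\lambda$. We will show that $Y_{0R}$ is surjective for large $R$.

For $\xi\in\ell^2(N)^q$, write $[\xi]_i$ for the functional $D\mapsto\langle D|_{H_i},\xi\rangle$. By the extension property, an equality between such functionals can be tested on any $G_{l,m}$ that contains the relevant groups. Put $\K_{ij}=\ker Y_{ij}^*$. Then
	\begin{equation}\label{K}
		[\xi]_i=[\eta]_j\quad\Longleftrightarrow\quad\xi\in\K_{ij}\ \text{ and }\ \eta=X_{ij}^*\xi .
	\end{equation}
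In particular, $X_{ij}^*$ maps $\K_{ij}$ bijectively onto $\K_{ji}$, with inverse $X_{ji}^*$.

\begin{lem}\label{kernel}
There is $k$ such that $\K_{ij}=0$ whenever $|i-j|\geq k$.
\end{lem}
\begin{proof}
The projection onto $\K_{ij}$ lies in $M_q(L(G_{i,j}))$. Its unnormalized trace $d_{|i-j|}$ depends only on $|i-j|$. It is an integer, by Linnell's theorem that kernels of matrices over the group algebra of a free group have integer dimension \cite{Lin}.

Suppose that $j$ lies strictly between $i$ and $l$, and that $[\xi]_i=[\eta]_l$. A cocycle on $G_{i,j}$ that vanishes on $H_j$ extends by zero to $G_{j,l}$, so it is annihilated by $[\xi]_i$. Thus $\K_{il}\subset\K_{ij}$. By (\ref{K}), moreover, $X_{ij}^*$ maps $\K_{il}$ injectively into $\K_{ji}\cap\K_{jl}$.

The sequence $d_l$ is therefore non-increasing, and equals a constant $d$ for all $l\geq k$, say. Taking $(i,j,l)=(-k,0,k)$ and comparing dimensions gives $\K_{0,-k}=\K_{0,k}$. Since $G_{-k,0}\cap G_{0,k}=H_0$, the projection onto this space lies in $M_q(L(H_0))$. By translation, the projection onto $\K_{ij}$ lies in $M_q(L(H_i))$ whenever $|i-j|\geq k$.

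Suppose $d>0$, and take $R=2k+2k_0$. There is a non-zero $\xi\in\K_{0R}$ supported on $H_0$. Then $\eta=X_{0R}^*\xi$ is a non-zero element of $\K_{R0}$, supported on finitely many cosets $gH_0$. The projection onto $\K_{R0}$ commutes with restriction to each coset $H_Rx$. By Lemma \ref{pingpong}, $H_Rx\cap gH_0$ has at most one element. Restricting $\eta$ to a suitable coset therefore gives a non-zero, finitely supported $\eta'\in\K_{R0}$. The vector $\xi'=X_{R0}^*\eta'$ is also finitely supported, and $[\xi']_0=[\eta']_R$.

Test this equality on coboundaries. If $(z_l)$ and $(z_l')$ are the bases of $H_0$ and $H_R$, we obtain
	\[
		f:=\sum_l(\lambda(z_l)^*-1)\xi_l'=\sum_l(\lambda(z_l')^*-1)\eta_l' .
	\]
Here $f\neq0$, because the boundary map of a forest is injective on finitely supported chains. The function $f$ is finitely supported, and it sums to zero on every coset $H_0x$ and on every coset $H_Rx$.

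Consider the graph in which each $x\in N$ is an edge joining $H_0x$ to $H_Rx$. The support of $f$ is a finite non-empty subgraph without leaves. But this graph is a forest, since $H_0$ and $H_R$ generate their free product. This contradiction shows that $d=0$.
\end{proof}

\begin{prop}\label{gap}
Let $R\geq R_0:=2k+2k_0$. Then every pair of cocycles on $H_0$ and $H_R$ extends to a cocycle on $G_{0,R}$.
\end{prop}
\begin{proof}
It suffices to show that $Y_{0R}^*$ is bounded below. Suppose that $\|\xi_m\|=1$ and $Y_{0R}^*\xi_m\to0$, and put $\eta_m=X_{0R}^*\xi_m$. Restriction from $G_{0,R}$ to $H_0$ is surjective, so $\liminf\|\eta_m\|\geq c$ for some $c>0$.

The functionals $[\xi_m]_0-[\eta_m]_R$ on the cocycles of $G_{0,R}$ tend to zero in norm. Test them on the cocycles that vanish on $G_{k,R}$, and then on those that vanish on $G_{0,R-k}$. This gives
	\[
		Y_{0k}^*\xi_m\to0,\qquad Y_{R,R-k}^*\eta_m\to0 .
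	\]
Let $P_\epsilon\in M_q(L(G_{0,k}))$ and $Q_\epsilon\in M_q(L(G_{R-k,R}))$ be the spectral projections of $Y_{0k}Y_{0k}^*$ and $Y_{R,R-k}Y_{R,R-k}^*$ for the interval $[0,\epsilon]$. Then $(1-P_\epsilon)\xi_m\to0$ and $(1-Q_\epsilon)\eta_m\to0$. Hence
	\begin{equation}\label{lower}
		\|Q_\epsilon X_{0R}^*P_\epsilon\|\geq c\qquad\text{for every }\epsilon>0 .
	\end{equation}

On the other hand, each entry of $Q_\epsilon X_{0R}^*P_\epsilon$ is a finite linear combination, with coefficients independent of $\epsilon$, of terms $xgy$. Here $x$ is an entry of $Q_\epsilon$, $y$ is an entry of $P_\epsilon$, and $g\in N$. By Lemmas \ref{pingpong} and \ref{freenorm},
	\[
		\|xgy\|=\|x\,(gyg^{-1})\|\leq\|x\|_2+\|y\|_2 .
	\]
By Lemma \ref{kernel}, the traces of $P_\epsilon$ and $Q_\epsilon$ tend to zero with $\epsilon$. This contradicts (\ref{lower}).
\end{proof}

\subsection{The isomorphism.}

\begin{thm}\label{main}
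Let $\Gamma=N\rtimes\langle t\rangle$ be finitely generated, with $N$ a non-trivial free group and $t$ of infinite order, and assume (\ref{hyp}). Then for all sufficiently large $R$,
	\[
		L\big(N\rtimes\langle t^R\rangle\big)\cong L(\F_\infty).
	\]
\end{thm}
\begin{proof}
Let $R\geq4R_0$ and $F=G_{0,R}$. By Proposition \ref{gap}, its translates and (\ref{amalgam}), a cocycle on $F$ can be prescribed arbitrarily on the five groups $H_0$, $H_{R_0}$, $H_{2R_0}$, $H_{3R_0}$, $H_R$. Let $h_1,\ldots,h_{2q}$ list the bases of $H_0$ and $H_R$, and let $b_l$ be a basis element of $H_{lR_0}$ for $l=1,2,3$. As a representation of $F$, the space $\ell^2(N)$ is a multiple of $\ell^2(F)$. So $(h_1,\ldots,h_{2q},b_1,b_2,b_3)$ is regular. Theorem \ref{complement} gives an isomorphism
	\begin{equation}\label{vertex}
		L(F)\cong L(H_0*H_R*\F_\infty)
	\end{equation}
that is the identity on $L(H_0)$ and on $L(H_R)$.

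The algebra of an HNN extension depends only on these data (\emph{cf.} \cite{U}). Indeed, it is generated by $L(F)$ and a unitary $u$ that implements $\phi^R\colon L(H_0)\to L(H_R)$. By Britton's lemma,
	\[
		\tau(x_0u^{\epsilon_1}x_1\cdots u^{\epsilon_l}x_l)=0\qquad(l\geq1,\ \epsilon_i=\pm1,\ x_i\in L(F)),
	\]
provided that $x_i\perp L(H_0)$ when $(\epsilon_i,\epsilon_{i+1})=(1,-1)$, and $x_i\perp L(H_R)$ when $(\epsilon_i,\epsilon_{i+1})=(-1,1)$. These rules determine all moments.

Hence (\ref{vertex}) extends to an isomorphism from $L(N\rtimes\langle t^R\rangle)$ onto the algebra of the HNN extension of $H_0*H_R*\F_\infty$ over $\phi^R$. That group is $H_0*\langle u\rangle*\F_\infty\cong\F_\infty$.
\end{proof}

A hyperbolic group is \emph{locally quasiconvex} if all its finitely generated subgroups are quasiconvex. The \emph{primitivity rank} $\pi(w)$ of an element $w\neq e$ of a free group is the least rank of a subgroup that contains $w$ as a non-primitive element, and is $\infty$ if there is no such subgroup. Proper powers have $\pi(w)=1$, and a generic $w\in\F_n$ has $\pi(w)=n$ \cite{P}.

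\begin{cor}\label{examples}
Let $\Gamma$ be a group that is not virtually cyclic and is of one of the following kinds:
\begin{enumerate}
\item[(1)] a locally quasiconvex hyperbolic group that is virtually free-by-cyclic;
\item[(2)] a convex cocompact discrete subgroup of $\mathrm{PSL}_2(\C)$ of infinite covolume;
\item[(3)] a one-relator group $\F_n/\langle\!\langle w\rangle\!\rangle$ with $\pi(w)\neq2$.
\end{enumerate}
Then $\Gamma$ has a finite index subgroup $\Gamma_0$ with $L(\Gamma_0)\cong L(\F_2)$, and $L(\Gamma)$ embeds in $L(\F_2)$.
\end{cor}
\begin{proof}
An infinite quasiconvex subgroup of a hyperbolic group has finite index in its normalizer. So in case (1), a free-by-cyclic subgroup of finite index satisfies (\ref{hyp}). Theorem \ref{main} gives $\Gamma_0$ with $L(\Gamma_0)\cong L(\F_\infty)$, and $L(\F_\infty)\cong L(\F_2)$ by \cite{OAI}. If $m=[\Gamma:\Gamma_0]$, then $L(\Gamma)\subset M_m(L(\Gamma_0))$, and $M_m(L(\F_\infty))\cong L(\F_\infty)$ \cite{VDN}.

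The other two cases reduce to (1). This is clear for virtually free groups. For the rest we use the theorem of Kielak and Linton \cite{KL}: a hyperbolic, virtually compact special group with $\mathrm{cd}_\Q=2$ and $b_2^{(2)}=0$ is virtually free-by-cyclic.

In case (2), $\Gamma$ is hyperbolic, and it is locally quasiconvex by a theorem of Thurston \cite[Proposition 7.1]{Mor}. It is virtually the group of a compact aspherical $3$-manifold with non-empty boundary, so $\mathrm{cd}_\Q\Gamma\leq2$. It is virtually compact special by \cite{W}, and $b_2^{(2)}(\Gamma)=0$ by \cite{LL}.

In case (3), $\mathrm{cd}_\Q\Gamma\leq2$, and $b_2^{(2)}(\Gamma)=0$ by \cite{DL}. The group is hyperbolic and virtually compact special, by \cite{W} if $\pi(w)=1$ and by \cite{L1} if $\pi(w)\geq3$. It is locally quasiconvex by \cite{L2}.
\end{proof}

\begin{rem}
If $\Gamma$ in Corollary \ref{examples} is icc, then the proof exhibits $L(\Gamma)$ as a finite index subfactor of $L(\F_2)$. So either $L(\Gamma)\cong L(\F_2)$, or a free group factor has a finite index subfactor that is not a free group factor. We have not decided between these two possibilities.
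\end{rem}

\end{document}
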